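\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rst}{\overset{\circ}{Ric}}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Vol}{\mathrm{Vol}}

\begin{document}

\title{Total $Q$-curvature and finiteness of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $\delta>0$, only finitely many compact smooth $4$-manifolds carry a conformal class with positive Yamabe constant and total $Q$-curvature at least $\delta$. In particular, the $L^2$ norm of the Weyl curvature of such a class is bounded in terms of $\delta$ alone.

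This removes both the Bach-flat assumption and the bound on the Weyl energy from a finiteness theorem of Chang, Qing and Yang. It also extends the finiteness theorem of Cheeger and Naber from positive Einstein metrics to an open, conformally invariant condition.

We first decrease a quadratic curvature functional, while the Yamabe constant prevents collapsing. This produces a conformal class with regularity estimates that do not depend on the manifold. We then study the blow-up limits of a metric of constant $\sigma_2$-curvature in that class.
\end{abstract}

\section{Introduction}

In dimension four, two conformal invariants play together the role of the total curvature of a surface. The first one is the Yamabe constant of a compact manifold $(M,g)$,
\[
Y_g=\inf\Bigl\{\int_M \bigl(6|\nabla u|^2+R_gu^2\bigr)dv_g,\ \|u\|_4=1\Bigr\}.
\]
The second one is the total $Q$-curvature,
\[
\F_2(g)=\int_M\sigma_2(g)\,dv_g,\qquad \sigma_2(g)=\frac1{24}R_g^2-\frac12|\rst_g|^2,
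\]
normalized so that it equals $16\pi^2$ on the round sphere. Here $\sigma_2(g)$ is the second symmetric function of the eigenvalues of $Ric_g-\frac16R_g\,g$. We write $\F_W$, $\F_R$ and $\F_{\rst}$ for the squared $L^2$ norms of the Weyl, scalar and traceless Ricci curvatures, the Weyl tensor being seen as an operator on $2$-forms. The Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
\F_W(g)+\F_2(g)=8\pi^2\chi(M).
\end{equation}
All compact manifolds in this paper are connected and without boundary. They need not be orientable.

When both invariants are positive, the topology is restricted. Gursky proved that $\F_2\leq16\pi^2$ (\cite{Gur99}). Chang, Gursky and Yang proved that the conformal class contains a metric of positive Ricci curvature (\cite{CGY02a}), and that $M$ is diffeomorphic to $S^4$ or $\R P^4$ if moreover $\F_W<\F_2$ (\cite{CGY03}). Larger values of the ratio $\F_W/\F_2$ are studied in \cite{CGZ18} and \cite{Lai26}.

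It is then natural to ask whether a positive lower bound on $\F_2$ leaves room for more than finitely many manifolds. Two partial answers are known.

\begin{thm}[Chang, Qing and Yang, \cite{CQY07}]\label{thm:CQY}
For all positive $\delta$ and $K$, there are finitely many diffeomorphism types of compact $4$-manifolds carrying a Bach-flat metric with $Y_g>0$, $\F_2(g)\geq\delta$ and $\F_W(g)\leq K$.
\end{thm}

\begin{thm}[Cheeger and Naber, \cite{CN15}]\label{thm:CN}
For all positive $v$ and $D$, there are finitely many diffeomorphism types of compact $4$-manifolds carrying a metric with $|Ric|\leq3$, volume at least $v$ and diameter at most $D$.
\end{thm}

The second theorem solved a conjecture of Anderson. It answers our question for Einstein metrics, since $Ric=3g$ gives $\F_2=6\Vol(M)$.

Both theorems assume either an equation or a pointwise bound. By \eqref{eq:GB}, the bound on $\F_W$ in the first one amounts to assuming that the Euler characteristic is bounded. An integral bound on the full curvature is also assumed in the finiteness theorems of Anderson and Cheeger (\cite{AC91}) and of Jiang and Wei (\cite{JW24}). Positive Ricci curvature cannot replace it: Perelman constructed metrics of positive Ricci curvature on connected sums of arbitrarily many copies of $\mathbb CP^2$, with uniform bounds on volume and diameter (\cite{Per97}). To our knowledge, it was not known whether $Y_g>0$ and $\F_2(g)\geq\delta$ bound the second Betti number.

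In this paper, we answer the question in full. Our starting point is an idea of Bour (\cite{Bou10}), who built on Gursky's inequality and on the work of Streets (\cite{Str12}). If one decreases
\begin{equation}\label{eq:Falpha}
\F^\alpha=(1-\alpha)\F_W+\frac\alpha2\F_{\rst}=\frac\alpha{24}\F_R-\F_2+(1-\alpha)8\pi^2\chi(M)
\end{equation}
from a value below $(1-\alpha)8\pi^2\chi(M)$, then the Yamabe constant stays away from zero. The metric therefore cannot collapse with bounded curvature, and one can blow up. Bour applied this to the gradient flow of $\F^\alpha$, and excluded singularities when the energy is small.

Here the energy is not small, and not even bounded. We add a small higher order term to $\F^\alpha$, in the manner of Sacks and Uhlenbeck (\cite{SU81}), and we minimize. The minimizer is only used for its conformal class, which satisfies local regularity estimates depending on $\delta$ alone.

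We then choose in this class a metric with constant $\sigma_2$. Its Ricci curvature is positive, so the slicing theorem of Cheeger and Naber applies to it. The rigidity that we need for the blow-up limits is algebraic: when $\sigma_2\geq0$ and $R\geq0$, a Ricci tensor with two null directions vanishes. This replaces the two-sided Ricci bound of Theorem~\ref{thm:CN}. The last part of the argument follows the decomposition into bodies and necks of \cite{AC91} and \cite{CN15}.

The paper is organized as follows. The results are stated in the remainder of this introduction. Section 2 relates the Yamabe constant to collapsing. In Section 3 we construct the minimizer and prove its regularity estimates. In Section 4 we show that metrics of constant $\sigma_2$ do not collapse. Section 5 describes their limits, and Section 6 contains the proofs of the main results. The appendix collects the facts from convergence theory that we use, together with an elliptic estimate.

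\subsection{General results}

\begin{thm}[Finiteness]\label{thm:main}
For every $\delta>0$, there are finitely many diffeomorphism types of compact $4$-manifolds carrying a metric $g$ such that
\[
Y_g>0\qquad\text{and}\qquad\F_2(g)\geq\delta.
\]
\end{thm}

\begin{cor}[A priori bound on the Weyl energy]\label{cor:weyl}
For every $\delta>0$, there exists $C(\delta)$ such that every compact Riemannian $4$-manifold with $Y_g>0$ and $\F_2(g)\geq\delta$ satisfies
\[
\int_M|W_g|^2dv_g\leq C(\delta).
\]
\end{cor}

The hypotheses cannot be dropped. Hyperbolic manifolds have arbitrarily large $\F_2$. Connected sums of copies of $S^1\times S^3$ carry metrics whose Yamabe constant is arbitrarily close to that of the sphere (\cite{Kob87}). Finally, Ozuch has recently announced positive Einstein metrics on infinitely many $4$-manifolds (\cite{Ozu26}), so that the condition $\F_2\geq\delta$ cannot be weakened to $\F_2>0$. Our proof uses compactness arguments and gives no explicit value for $C(\delta)$.

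\subsection{Application to integral pinching}

The next condition is the one under which the singularities of the gradient flow of $\F^\alpha$ are described in \cite{Bou10}. It involves no Weyl curvature.

\begin{cor}\label{cor:pinching}
Let $y>0$ and $\alpha\in(0,1)$. There are finitely many diffeomorphism types of compact $4$-manifolds carrying a metric such that
\[
Y_g\geq y\qquad\text{and}\qquad\int_M|\rst_g|^2dv_g\leq\frac{1-\alpha}{12}\int_MR_g^2\,dv_g.
\]
\end{cor}

\section{The Yamabe constant and collapsing}

\begin{lem}[Gursky, \cite{Gur99}]\label{lem:Gursky}
If $(M,g)$ is a compact $4$-manifold with $Y_g>0$, then
\[
24\,\F_2(g)\leq Y_g^2\leq384\pi^2.
\]
\end{lem}
\begin{proof}
All three terms are conformally invariant, so we may take for $g$ a Yamabe metric. Then $Y_g^2=\F_R(g)\geq24\F_2(g)$. The second inequality is Aubin's comparison with the sphere.
\end{proof}

\begin{lem}\label{lem:noncollapse}
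For every $y>0$ there exists $c(y)>0$ with the following property. If $Y_g\geq y$ and $|Rm|\leq r^{-2}$ on $B(x,r)$, then $\Vol B(z,s)\geq c\,s^4$ for all $s\leq r$ and all balls $B(z,s)\subset B(x,r)$.
\end{lem}
\begin{proof}
Let $\nu(s)=s^{-4}\Vol B(z,s)$. Apply the Yamabe inequality to a Lipschitz cut-off function which equals $1$ on $B(z,s/2)$ and vanishes outside $B(z,s)$. This gives $\nu(s/2)\leq C\nu(s)^2$, with $C=C(y)$. If $\nu(s)<\frac1{2C}$, then $\nu(2^{-k}s)\to0$, which is impossible on a smooth manifold.
\end{proof}

\section{Critical metrics}

From now on $\delta\in(0,16\pi^2]$ is fixed, and $\mathcal M(\delta)$ denotes the class of manifolds in Theorem~\ref{thm:main}. We write $\Delta=\nabla^*\nabla$.

\begin{prop}\label{prop:good}
There exist constants $\Lambda$ and $C_l$, $l\in\mathbb N$, depending only on $\delta$, such that every $M\in\mathcal M(\delta)$ carries a smooth metric $g$ with the following properties.
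\begin{enumerate}
\item $Y_g\geq\sqrt{12\delta}$, $\F_2(g)\geq\delta/2$ and $\F_R(g)\leq\Lambda$.
\item If $|\nabla^iRm|\leq r^{-2-i}$ on a ball $B(x,r)$ for $0\leq i\leq3$, then $|\nabla^lRm|\leq C_l\,r^{-2-l}$ on $B(x,r/2)$ for all $l$.
\end{enumerate}
\end{prop}

Both properties are invariant under scaling of $g$. The metric will be a minimizer of
\[
\mathcal G_\tau(g)=\frac\alpha{24}\F_R(g)-\F_2(g)+\tau\int_M|\nabla^3Rm_g|^2dv_g,\qquad\alpha=\frac\delta{64\pi^2}.
\]
By \eqref{eq:Falpha}, $\mathcal G_0$ differs from $\F^\alpha$ by a constant. The parameter $\tau>0$ will depend on $M$, so the estimates must not depend on $\tau$. We begin with the existence of the minimizer.

\begin{lem}\label{lem:minimizer}
Let $M\in\mathcal M(\delta)$. For some $\tau>0$, the functional $\mathcal G_\tau$ attains its infimum among the metrics of class $H^5$, of volume $1$ and with positive Yamabe constant. A minimizer $g$ satisfies the first property of Proposition~\ref{prop:good}, and
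\begin{equation}\label{eq:EL0}
\nabla\mathcal G_\tau(g)=\lambda g\qquad\text{with }|\lambda|\leq12\pi^2.
\end{equation}
\end{lem}
\begin{proof}
Let $g_0$ be a Yamabe metric of volume $1$ with $Y_{g_0}>0$ and $\F_2(g_0)\geq\delta$. Lemma~\ref{lem:Gursky} gives $\frac\alpha{24}\F_R(g_0)\leq\delta/4$. We can thus fix $\tau>0$ such that $\mathcal G_\tau(g_0)<-\delta/2$.

Any metric with $Y_g>0$ and $\mathcal G_\tau(g)\leq-\delta/2$ has $\F_2(g)\geq\delta/2$. By Lemma~\ref{lem:Gursky}, it then satisfies
\begin{equation}\label{eq:bounds}
Y_g\geq\sqrt{12\delta}\qquad\text{and}\qquad\frac\alpha{24}\F_R(g)+\tau\int_M|\nabla^3Rm|^2dv\leq16\pi^2.
\end{equation}
Together with \eqref{eq:GB}, this also bounds $\|Rm\|_2$, by a constant which depends on $\chi(M)$.

Smooth metrics are dense in $H^5$, and $H^5\subset C^2$, so there is a smooth minimizing sequence $(g_i)$. We claim that $K_i=\|Rm_{g_i}\|_\infty$ is bounded. Otherwise, along a subsequence, the metrics $K_ig_i$ satisfy $|Rm|\leq1$, with equality at some point $x_i$. Their volume tends to infinity, and their injectivity radius is bounded below by Lemma~\ref{lem:noncollapse}. For these metrics, Hamilton's interpolation inequality (\cite{Ham82}, Section 12) gives
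\[
\int_M|\nabla Rm|^6dv\leq C\int_M|\nabla^3Rm|^2dv\leq C\tau^{-1}K_i^{-3}\longrightarrow0.
\]
By Morrey's inequality, for each fixed $L$ we have $|Rm|\geq\frac12$ on $B(x_i,L)$ when $i$ is large. The diameter tends to infinity, so this ball has volume at least $cL$. For large $L$, this contradicts the scale invariant bound on $\|Rm\|_2$.

The metrics $g_i$ therefore have bounded curvature and injectivity radius bounded below. Since they have volume $1$, their diameter is bounded. Their curvature is bounded in $H^3$, so they are bounded in $H^5$ in harmonic coordinates. Up to diffeomorphisms, a subsequence converges weakly in $H^5$ and strongly in $C^2$ to a metric $g$. This limit satisfies \eqref{eq:bounds}, and it is a minimizer by lower semicontinuity.

The condition $Y>0$ is open, so $\nabla\mathcal G_\tau(g)=\lambda g$ in the weak sense. Differentiating $\mathcal G_\tau(cg)$ at $c=1$ gives $4\lambda=-3\tau\int_M|\nabla^3Rm|^2dv$, whence the bound on $\lambda$.
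\end{proof}

\begin{proof}[Proof of the Proposition]
We show that the minimizer is smooth and has the second property. Up to terms that are quadratic in the curvature, we have (see \cite{Bes87}, chapter 4.H, or \cite{Bou10}, Section 3)
\begin{gather*}
\nabla\F_{Rm}=\Delta Ric+\tfrac12\nabla^2R,\qquad\nabla\F_R=2(\Delta R\,g+\nabla^2R),\\
-\nabla\F_2=\tfrac12\Delta Ric+\tfrac14\nabla^2R-\tfrac1{12}(\Delta R\,g+\nabla^2R),
\end{gather*}
where $\F_{Rm}=\int|Rm|^2dv$. The same computation, with three more integrations by parts, shows that the gradient of $\int|\nabla^3Rm|^2dv$ is $\Delta^3(\Delta Ric+\frac12\nabla^2R)$, up to a sum of terms
\begin{equation}\label{eq:Q}
\nabla^{i_1}Rm*\dots*\nabla^{i_p}Rm,\qquad p\geq2,\quad i_1+\dots+i_p=10-2p.
\end{equation}
Equation \eqref{eq:EL0} and its trace therefore take the form
\begin{align}
\bigl(\tfrac12+\tau\Delta^3\bigr)\Delta Ric&=\tfrac{1-\alpha}{12}(\Delta R\,g+\nabla^2R)-\tfrac14\nabla^2R-\tfrac\tau2\Delta^3\nabla^2R+\lambda g+P+\tau Q,\label{eq:ELRic}\\
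\bigl(\tfrac\alpha2+\tau\Delta^3\bigr)\Delta R&=8\lambda+P'+\tau Q'.\label{eq:ELR}
\end{align}
Here $P$ and $P'$ are quadratic in $Rm$, while $Q$ and $Q'$ are sums of terms \eqref{eq:Q}.

We work in harmonic coordinates, and suppose that $g$ is locally bounded in $H^{s+2}$ for some integer $s\geq3$. Then $Rm\in H^s$. Since $s>2$, the multiplication theorem for Sobolev spaces gives $P,P'\in H^s$ and $Q,Q'\in H^{s-6}$. We gain one derivative in three steps.

First, Lemma~\ref{lem:elliptic} applied to \eqref{eq:ELR} gives $\Delta R\in H^{s-1}$, so that $R\in H^{s+1}$. The right-hand side of \eqref{eq:ELRic} is then of the form $f_0+\tau f_1$, with $f_0\in H^{s-1}$ and $f_1\in H^{s-7}$. Next, the same lemma gives $\Delta Ric\in H^{s-1}$, so that $Ric\in H^{s+1}$. Finally, the equation for the metric in harmonic coordinates gives $g\in H^{s+3}$.

Each bound holds on a slightly smaller ball. It depends on $\alpha$, $s$, an upper bound for $|\lambda|$ and the previous bound, but not on $\tau$. Starting from $s=3$, we see that $g$ is smooth.

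Now let $B(x,r)$ be a ball as in the second property. Since the volume is $1$, Lemma~\ref{lem:noncollapse} gives $r\leq C(\delta)$. The metric $r^{-2}g$ satisfies \eqref{eq:ELRic} and \eqref{eq:ELR} with $\tau r^{-6}$ and $\lambda r^4$ in place of $\tau$ and $\lambda$, and $|\lambda r^4|\leq C(\delta)$. By the assumption and Lemma~\ref{lem:noncollapse}, every point of the half ball has a harmonic chart of definite size, in which this metric is bounded in $H^5$. The iteration above then bounds all its derivatives in terms of $\delta$.
\end{proof}

\section{Metrics of constant $\sigma_2$-curvature}

We use the following existence theorem and local estimate.

\begin{thm}[Chang, Gursky and Yang, \cite{CGY02b}]\label{thm:existence}
If $(M,g)$ is a compact $4$-manifold with $Y_g>0$ and $\F_2(g)>0$, there is a smooth metric $h$ conformal to $g$ such that $R_h>0$ and $\sigma_2(h)$ is a positive constant.
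\end{thm}

\begin{thm}[Guan and Wang, \cite{GW03}; S. Chen, \cite{Che05}]\label{thm:local}
Let $h=e^{-2w}g$ be a smooth metric on a coordinate ball $B$, with $R_h>0$ and $\sigma_2(h)$ equal to a constant in $(0,K]$. On any smaller ball, $|\nabla w|$ and $|\nabla^2w|$ are bounded in terms of $K$, the two balls, $\inf_Bw$ and the $C^4$ norms of $g$ and $g^{-1}$.
\end{thm}

The rigidity of the blow-up limits will come from the next inequalities.

\begin{lem}\label{lem:algebra}
Suppose that $R\geq\sqrt{12}\,|\rst|$ at a point, that is, $R\geq0$ and $\sigma_2\geq0$. Then the eigenvalues $\lambda_1\leq\dots\leq\lambda_4$ of the Ricci tensor satisfy
\[
\lambda_1\geq0,\qquad R\lambda_1\geq3\sigma_2,\qquad\lambda_1+\lambda_2\geq\tfrac15R.
\]
If $\lambda_1=0$, then $\lambda_2=\lambda_3=\lambda_4$.
\end{lem}
\begin{proof}
Since $\rst$ is traceless,
\[
\lambda_1\geq\tfrac14R-\tfrac{\sqrt3}2|\rst|\geq0\qquad\text{and}\qquad\lambda_1+\lambda_2\geq\tfrac12R-|\rst|\geq\tfrac15R.
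\]
Equality in the very first inequality forces $\lambda_2=\lambda_3=\lambda_4$. Multiplying that inequality by $\frac12R\geq\frac14R+\frac{\sqrt3}2|\rst|$ gives $\frac12R\lambda_1\geq\frac32\sigma_2$.
\end{proof}

The bound $\lambda_1\geq3\sigma_2/R$ does not allow us to use Myers' theorem, because we have no upper bound on $R$. We bound the diameter by another argument.

\begin{prop}\label{prop:diameter}
There exists $D(\delta)$ such that every compact $4$-manifold $(M,h)$ with volume $1$, $R>0$ and $\sigma_2\geq\delta/2$ has diameter at most $D(\delta)$.
\end{prop}
\begin{proof}
Consider a sequence of such manifolds whose diameters $D$ tend to infinity. We omit the index. The Ricci curvature is positive by Lemma~\ref{lem:algebra}. We will find a point where $\lambda_1$ is very small and $R$ is not too large.

Let $p$ be the midpoint of a minimizing geodesic of length $D$, and let $L=D^{0.99}$. At scale $L$, the limit based at $p$ contains a line. By Theorem~\ref{thm:splitting}, $B(p,2L)$ carries an $\epsilon$-splitting function $u$, with $\epsilon\to0$. By \eqref{eq:Bochner} and the maximal inequality, there is $x\in B(p,L/2)$ such that
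\begin{equation}\label{eq:maximal}
\fint_{B(x,r)}\Bigl(\bigl||\nabla u|^2-1\bigr|^2+L^2|\nabla^2u|^2+L^2Ric(\nabla u,\nabla u)\Bigr)\leq C\epsilon\qquad\text{for all }r\leq L/2.
\end{equation}

The Bishop--Gromov inequality gives
\[
\Vol B(x,D^{-1/2})\leq CD^{-2}\qquad\text{and}\qquad\Vol B(x,D^{0.98})\geq D^{-0.08}.
\]
Since $1.92/1.48>5/4$, for large $D$ there is $r\in[D^{-1/2},D^{0.98}]$ such that
\begin{equation}\label{eq:doubling}
\Vol B(x,2r)\geq2^{5/4}\,\Vol B(x,r).
\end{equation}

We blow up at $x$ at scale $r$. As $r/L\to0$, \eqref{eq:maximal} shows that a subsequence converges to a product $\R\times X$. If $X$ were a point, the limit measure would be the Lebesgue measure, which contradicts \eqref{eq:doubling}. So $X$ contains a segment starting at the base point. At an interior point of this segment, the tangent cones of $\R\times X$ split off $\R^2$.

Consequently, there is $\xi>0$, independent of the index, and a ball $B'$ of radius $\xi r$ such that $2B'\subset B(x,r)$ carries a $10^{-3}$-splitting map $(v^1,v^2)$ to $\R^2$. By \eqref{eq:Bochner}, on at least half of $B'$ the vectors $\nabla v^1$, $\nabla v^2$ are nearly orthonormal and $Ric(\nabla v^a,\nabla v^a)\leq Cr^{-2}$. At these points, Lemma~\ref{lem:algebra} gives
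\[
R\leq5(\lambda_1+\lambda_2)\leq Cr^{-2}\leq CD.
\]
On the other hand, $B'$ fills a definite fraction of $B(x,r)$. So by \eqref{eq:maximal}, we have $\lambda_1\leq L^{-2}$ outside a subset of $B'$ whose relative volume tends to zero. At a point where both bounds hold,
\[
\tfrac32\delta\leq3\sigma_2\leq R\lambda_1\leq CD^{-0.98},
\]
a contradiction.
\end{proof}

\section{Limit spaces}

For each $M\in\mathcal M(\delta)$, we fix a metric $g$ given by Proposition~\ref{prop:good}. We also fix a conformal metric $h=e^{-2w}g$ of volume $1$ given by Theorem~\ref{thm:existence}. Then $\sigma_2(h)=\F_2(g)\in[\delta/2,16\pi^2]$.

From now on, distances, balls and volumes refer to $h$. The volume ratio
\[
\Theta(x,r)=\frac{2\,\Vol B(x,r)}{\pi^2r^4}
\]
is nonincreasing in $r$ and at most $1$. By Proposition~\ref{prop:diameter}, it is bounded below by a positive constant depending only on $\delta$ when $r\leq1$. We also consider the measure
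\[
m=R_g^2\,dv_g,
\]
whose total mass is at most $\Lambda$. It does not change when $g$ or $h$ is rescaled.

By a \emph{limit}, we mean a pointed Gromov--Hausdorff limit $X$ of a sequence $(M_j,s_j^{-2}h_j,p_j)$, with $M_j\in\mathcal M(\delta)$ and $s_j\leq1$. It is endowed with a weak limit of the measures $m_j$, still denoted by $m$. Limits are non-collapsed. By a diagonal argument, pointed limits and tangent cones of limits are again limits. For $x\in X$, we set
\[
\theta(x)=\lim_{r\to0}\Theta(x,r)\qquad\text{and}\qquad a(x)=m(\{x\}).
\]

\subsection{$\epsilon$-regularity}

\begin{defn}
The regularity scale $\rho(x)$ is the largest $r\leq1$ such that, on $B(x,r)$,
\[
|\nabla w|_h\leq r^{-1}\qquad\text{and}\qquad e^{(2+i)w}\,|\nabla_g^iRm_g|_g\leq r^{-2-i}\quad\text{for }0\leq i\leq3.
\]
\end{defn}

The function $\rho$ is positive and $1$-Lipschitz. The conditions that define it do not change when $g$ is multiplied by a constant. When we rescale $h$, we rescale $\rho$ as a length.

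\begin{lem}\label{lem:compact}
Let $(M_j,s_j^{-2}h_j,x_j)$ converge to $(X,x)$. Suppose that, after rescaling, $\rho\geq c>0$ on $B(x_j,r)$. Multiply $g_j$ by a constant so that $w_j(x_j)=0$. Then along a subsequence, locally on $B(x,r)$, the metrics $g_j$ converge smoothly, and $w_j$ converges in $C^{1,\gamma}$ for all $\gamma<1$. The limit of the rescaled $h_j$ is a $C^{1,1}$ metric, which satisfies $R\geq\sqrt{12}\,|\rst|$ almost everywhere.
\end{lem}
\begin{proof}
The functions $w_j$ are uniformly Lipschitz, hence bounded on $B(x_j,r)$. So $g_j$ is uniformly equivalent to the rescaled $h_j$ there, and its curvature is bounded together with three derivatives. Proposition~\ref{prop:good} and Lemma~\ref{lem:noncollapse} give local bounds on $g_j$ to all orders in harmonic coordinates.

The rescaled $h_j$ has constant $\sigma_2\leq16\pi^2$, so Theorem~\ref{thm:local} bounds $w_j$ locally in $C^2$. The Ricci tensor of $h_j$ is affine in $\nabla^2w_j$, and hence converges weakly. The condition $R\geq\sqrt{12}\,|\rst|$ is convex, so it passes to the limit.
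\end{proof}

The next proof follows Anderson's blow-up argument (\cite{And90}).

\begin{prop}\label{prop:epsreg}
There exists $\epsilon_0(\delta)>0$ such that if $r\leq1$, $\Theta(x,r)\geq1-\epsilon_0$ and $m(B(x,r))\leq\epsilon_0$, then $\rho(x)\geq\epsilon_0r$.
\end{prop}
\begin{proof}
Otherwise there are balls $B(x_j,r_j)$ such that
\[
\Theta(x_j,r_j)\to1,\qquad m_j(B(x_j,r_j))\to0\qquad\text{and}\qquad\rho(x_j)/r_j\to0.
\]
Let $y_j$ minimize $\rho(y)/(\frac12r_j-d(x_j,y))$ on $B(x_j,r_j/2)$, and rescale so that $\rho(y_j)=1$. Then for each $L$, we have $\rho\geq\frac12$ on $B(y_j,L)$ when $j$ is large. Lemma~\ref{lem:compact} gives a complete limit $h_\infty$, and a smooth metric $g_\infty=e^{2w_\infty}h_\infty$.

By Theorem~\ref{thm:CC}, the balls $B(x_j,r_j)$ are almost Euclidean, and $\Theta(y_j,r_j/4)\to1$. By monotonicity, all volume ratios of $h_\infty$ at the base point equal $1$. So $h_\infty$ is the Euclidean metric of $\R^4$.

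Since $m_j(B(x_j,r_j))\to0$, the metric $g_\infty$ is scalar-flat. Thus $e^{w_\infty}$ is a positive harmonic function on $\R^4$. It is constant, and $g_\infty$ is flat.

All the quantities in the definition of $\rho$ therefore tend to zero on $B(y_j,2)$. It follows that $\rho(y_j)\geq2$ for large $j$, a contradiction.
\end{proof}

We say that a point $x$ of a limit is \emph{singular} if $\theta(x)\leq1-\epsilon_0$ or $a(x)\geq\epsilon_0$, and \emph{regular} otherwise. By volume convergence, Proposition~\ref{prop:epsreg} and Lemma~\ref{lem:compact} apply near a regular point. Hence the regular set is open, it is a $C^{1,1}$ Riemannian manifold on which the convergence is $C^{1,\gamma}$, and
\begin{equation}\label{eq:gap}
\theta(x)=1\quad\text{and}\quad a(x)=0\qquad\text{at every regular point.}
\end{equation}
Conversely, if $x_j\to x$ and the rescaled $\rho(x_j)$ is at least $c$, then all points of $B(x,c)$ are regular.

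\subsection{Limit cones}

\begin{prop}\label{prop:cones}
A limit of the form $X=\R^k\times C(Z)$, with $k\geq1$, is isometric to $\R^4$.
\end{prop}

Here $C(Z)$ is the metric cone over a compact space $Z$. The cases $k=2$ and $k=1$ are modeled on Section 5 of \cite{CN15}, with Lemma~\ref{lem:algebra} in place of the Einstein condition.

\begin{proof}
We can suppose that $m=0$. Indeed, $m$ has finite mass, so it tends to zero on every ball of fixed radius whose center goes to infinity along $\R^k$. These translations give a new limit which is isometric to $X$.

We argue by descending induction on $k$. For $k\geq3$, the result follows from Theorem~\ref{thm:CC}, which excludes the half-space. For $k\leq2$, the tangent cones at a point outside the axis $\R^k\times\{o\}$ split off $\R^{k+1}$. They are Euclidean by induction, so all points outside the axis are regular. In what follows, the approximating manifolds are rescaled, and their base points $p_j$ converge to $(0,o)$.

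\medskip
\noindent{\bf If $\mathbf{k=2}$:} Then $Z$ is a circle of length at most $2\pi$. Suppose that its length is less than $2\pi$, so that $(0,o)$ is singular.

Let $u_j:B(p_j,2)\to\R^2$ be $\epsilon_j$-splitting maps converging to the projection, with $\epsilon_j\to0$. By Theorem~\ref{thm:slicing}, there are $b_j\to0$ in $\R^2$ and $\epsilon_j'\to0$ such that the slice $\Sigma_j=u_j^{-1}(b_j)\cap\bar B(p_j,1)$ has the following property. For all $x\in\Sigma_j\cap B(p_j,1)$ and $r\leq1$, there is $A\in GL_2(\R)$ such that $A\circ u_j$ is an $\epsilon_j'$-splitting map on $B(x,r)$.

On the regular set, the harmonic maps $u_j$ converge in $C^1$ to a submersion. So every point of $\{0\}\times C(Z)$ at distance in $(0,1)$ from the vertex is a limit of points of $\Sigma_j$.

Let $x_j$ minimize $\rho$ on $\Sigma_j$, and let $r_j=\rho(x_j)$. If $r_j$ were bounded below along a subsequence, the vertex would be regular. So $r_j\to0$. Moreover $x_j\to(0,o)$, since all other points of $\{0\}\times C(Z)$ are regular.

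We now rescale so that $r_j=1$. Choose $L_j\to\infty$ slowly, and $A_j\in GL_2(\R)$ such that $v_j=A_j(u_j-b_j)$ is an $\epsilon_j'$-splitting map on $B(x_j,L_j)$. If $L_j$ grows slowly enough, then on each ball $B(x_j,L)$ of fixed radius, $v_j$ is a splitting map whose error tends to zero. A subsequence therefore converges to a product $X'=\R^2\times S$, and $v_j$ converges to the projection. The measure $m$ vanishes on $X'$.

Let $S'\subset\{0\}\times S$ be the Hausdorff limit of the slices $\Sigma_j$. It is closed and contains the base point. Its points are regular, since $\rho\geq1$ on $\Sigma_j$. Near each of them, $v_j$ converges in $C^1$ to a submersion, so $S'$ is also open in $\{0\}\times S$. As $S$ is connected, $S'=\{0\}\times S$.

Thus a neighborhood of $\{0\}\times S$ is a $C^{1,1}$ Riemannian manifold with two parallel vector fields. Its Ricci tensor has two null directions, so it vanishes by Lemmas~\ref{lem:compact} and~\ref{lem:algebra}. Hence $S$ is a complete flat surface. Since $X'$ has Euclidean volume growth, $S$ is a plane and $X'=\R^4$. Proposition~\ref{prop:epsreg}, applied to large balls, now gives $\rho(x_j)\to\infty$. This contradicts $\rho(x_j)=1$.

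\medskip
\noindent{\bf If $\mathbf{k=1}$:} Outside the axis, the Ricci tensor vanishes in the direction of $\R$ and in the radial direction of the cone. By Lemma~\ref{lem:algebra}, it vanishes identically. So $Z$ is a closed surface of curvature $1$. It is connected by the splitting theorem, hence it is the round $S^2$ or $\R P^2$. In the first case $X=\R^4$.

To exclude the second case, take smooth functions $u_j$ and $f_j$ on $B(p_j,4)$ which converge to the coordinate on $\R$ and to the distance to the axis. We can choose them so that the convergence is uniform, and $C^1$ away from the axis. Let $b_j\to0$ be regular values of $u_j$. For large $j$, the set $\{u_j=b_j,\ f_j\leq1\}$ is a compact $3$-manifold whose boundary is diffeomorphic to $Z$. The Euler characteristic of such a boundary is even, so $Z$ is not $\R P^2$.
\end{proof}

\begin{cor}\label{cor:discrete}
In a limit which is a cone, $\theta=1$ outside the vertex. In any limit, every bounded set contains finitely many singular points.
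\end{cor}
\begin{proof}
The tangent cones of a cone at a point other than the vertex split off a line. This gives the first assertion.

Suppose that distinct singular points $x_i$ converge to $x$. After rescaling by $d(x,x_i)^{-1}$, a subsequence converges to a point at distance $1$ from the vertex in a tangent cone at $x$. The density at this point is $1$. By volume convergence and monotonicity, $\theta(x_i)\to1$. Moreover $a(x_i)\to0$, since $m$ is finite. So $x_i$ is regular for large $i$, a contradiction.
\end{proof}

\subsection{Necks}

\begin{prop}\label{prop:neck}
There exist $\eta\in(0,\epsilon_0/2)$ and $C$, depending only on $\delta$, with the following property. Let $y\in M$, $d=d(y,\cdot)$ and $0<r_0<r_1\leq\eta$. Suppose that
\begin{equation}\label{eq:pinched}
\Theta(y,\eta r_0)-\Theta(y,r_1/\eta)\leq2\eta\qquad\text{and}\qquad m\bigl(\{\eta r_0<d<r_1/\eta\}\bigr)\leq2\eta.
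\end{equation}
Then on $\{r_0/2<d<2r_1\}$ we have $\rho\geq d/C$, and there is a smooth function $f$ such that
\[
|f-d|\leq d/100,\qquad|\nabla f|\geq\tfrac12,\qquad|\nabla^2f|\leq C/d.
\]
Moreover, $\{r_0\leq f\leq r_1\}$ is diffeomorphic to $Z\times[0,1]$, where $Z$ is a spherical space form.
\end{prop}
\begin{proof}
We first work at a single scale. Take a sequence satisfying \eqref{eq:pinched} with $\eta\to0$, and blow up at $y$ at any scales $r\in[r_0,r_1]$. In the limit, $\Theta(y,\cdot)$ is constant and $m$ vanishes outside $y$. By Theorem~\ref{thm:CC}, the limit is a cone $C(Z)$. By Corollary~\ref{cor:discrete}, it is regular outside the vertex. Its link $Z$ is a closed $3$-manifold, which is connected by the splitting theorem.

The Ricci tensor of the cone vanishes in the radial direction. By Lemma~\ref{lem:algebra}, its three other eigenvalues are equal and nonnegative. So the Ricci tensor of $Z$ is pointwise a multiple of the metric, with a factor at least $2$. The contracted Bianchi identity holds in the sense of distributions, and shows that this factor is constant. Hence $Z$ is a spherical space form.

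Away from the vertex, the convergence is $C^{1,\gamma}$ with uniform $C^{1,1}$ bounds. Minimizing geodesics issued from $y$ converge there in $C^1$ to the radial lines of the cone. We can thus transplant a smoothing of the radial function to the approximating manifolds.

By contradiction, we obtain the following statement. For every $\xi>0$, there are $\eta$ and $C$ such that, for each $r\in[r_0,r_1]$, the annulus $\{r/4<d<4r\}$ satisfies $\rho\geq r/C$ and carries a smooth function $f_r$ with
\[
|f_r-d|\leq\xi r,\qquad|\nabla f_r-\dot\gamma|\leq\xi,\qquad|\nabla^2f_r|\leq C/r.
\]
Here $\dot\gamma$ is the final velocity of any unit speed minimizing geodesic from $y$ to the point considered. The level set $\{f_r=r\}$ is a spherical space form.

On their overlaps, these functions are $C^1$-close to each other. We fix $\xi$ small, and glue the functions $f_r$ for dyadic values of $r$ by a partition of unity whose gradient and Hessian are bounded by a universal constant times $d^{-1}$, and by $Cd^{-2}$. The resulting function $f$ satisfies the required estimates. Its gradient flow trivializes $\{r_0\leq f\leq r_1\}$. Linear interpolation between $f$ and $f_r$ creates no critical point, so their level sets are diffeomorphic.
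\end{proof}

\section{Proofs of the main theorems}

\paragraph{Proof of Theorem \ref{thm:main}}
Let $(M_j)$ be a sequence in $\mathcal M(\delta)$. It suffices to find a subsequence which contains finitely many diffeomorphism types. We pass to subsequences without further notice. For a point $x$ of a limit, we set
\[
\iota(x)=\theta(x)-a(x)\in[-\Lambda,1].
\]

\medskip
\noindent 1. \emph{The next scale at a singular point.} Let $X$ be a limit of the sequence at scales $s_j$. Let $x\in X$ be singular, and let $x_j\to x$. By Corollary~\ref{cor:discrete}, we can choose $t\in(0,1)$ so small that $\bar B(x,t)$ contains no other singular point, and that
\begin{equation}\label{eq:outer}
\Theta(x,t)>\theta(x)-\eta,\qquad m(\bar B(x,t))<a(x)+\eta.
\end{equation}
Let $r_j$ be the infimum of the radii $r$ for which there exists $y\in\bar B(x_j,ts_j)$ with
\begin{equation}\label{eq:inner}
\Theta(y,r)\leq\theta(x)+\eta,\qquad m_j(\bar B(y,r))\geq a(x)-\eta.
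\end{equation}

As $x$ is singular and $\eta<\epsilon_0/2$, we have $\theta(x)+\eta<1$ or $a(x)-\eta>0$. Since $M_j$ is smooth, $r_j$ is positive, and it is attained at some point $y_j$. For each fixed $t'>0$, the pair $(x_j,t's_j)$ satisfies \eqref{eq:inner} when $j$ is large. So $r_j/s_j\to0$.

A limit point $y\in X$ of $(y_j)$ satisfies $\theta(y)\leq\theta(x)+\eta$ and $a(y)\geq a(x)-\eta$. It is singular by \eqref{eq:gap}, so it is equal to $x$. Hence $y_j\to x$.

By \eqref{eq:outer} and \eqref{eq:inner}, Proposition~\ref{prop:neck} applies at $y_j$, between the radii $r_j/\eta$ and $\eta ts_j$. It provides a neck, diffeomorphic to the product of a spherical space form with an interval.

Let $X'$ be a limit of $(M_j,r_j^{-2}h_j,y_j)$. The lower bound on $\rho$ in the neck shows that the singular points of $X'$ lie within distance $\frac1{2\eta}$ of the base point. So there are finitely many of them.

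Let $x'\in X'$ be the limit of points $x_j'$. These points converge to $x$ in $X$, so monotonicity gives $\theta(x')\geq\theta(x)$ and $a(x')\leq a(x)$. If we had both $\theta(x')<\theta(x)+\eta$ and $a(x')>a(x)-\eta$, then $(x_j',r_j/2)$ would satisfy \eqref{eq:inner} for large $j$. This is excluded by the definition of $r_j$. Therefore
\begin{equation}\label{eq:gain}
\iota(x')\geq\iota(x)+\eta.
\end{equation}

\medskip
\noindent 2. \emph{Bodies and necks.} We start from the compact limit of $(M_j,h_j)$, and apply the first step to each of its singular points. We then apply it to each singular point of the new limits, and so on. At each stage, we take the radii $t$ small enough for the corresponding balls to be disjoint, and disjoint from the previous neck.

Each limit has finitely many singular points. By \eqref{eq:gain}, the process stops after at most $1+(1+\Lambda)/\eta$ generations. We obtain a finite tree of limits, which does not depend on $j$.

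Remove the interiors of the necks from $M_j$. What remains is a union of compact manifolds with boundary, which we call bodies, one for each limit in the tree. At its own scale, a body converges to a compact subset of the regular set of the corresponding limit. Its boundary consists of level sets of the functions given by Proposition~\ref{prop:neck}. By Lemma~\ref{lem:compact} and the estimates on these functions, the bodies converge in $C^1$, together with their boundaries. So the diffeomorphism type of each body is eventually independent of $j$.

\medskip
\noindent 3. \emph{Gluing.} The necks are products. So for large $j$, the manifold $M_j$ is obtained from a fixed finite family of compact manifolds by identifying their boundary components in pairs. These components are spherical space forms, and the result only depends on the isotopy classes of the gluing maps. The mapping class group of a three-dimensional spherical space form is finite (\cite{McC02}). Hence only finitely many diffeomorphism types occur among the $M_j$.\qed

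\paragraph{Proof of Corollary \ref{cor:weyl}}
By Theorem~\ref{thm:main}, the Euler characteristic is bounded on $\mathcal M(\delta)$. For the given metric, \eqref{eq:GB} gives $\F_W(g)\leq8\pi^2\chi(M)-\delta$.\qed

\paragraph{Proof of Corollary \ref{cor:pinching}}
The constant test function and the Cauchy--Schwarz inequality give $\F_R(g)\geq Y_g^2$. The pinching assumption then yields
\[
\F_2(g)\geq\frac\alpha{24}\F_R(g)\geq\frac\alpha{24}y^2,
\]
and Theorem~\ref{thm:main} applies.\qed

\section{Appendix}

\subsection{Limits of manifolds with nonnegative Ricci curvature}

In this subsection, all manifolds are complete, of dimension four, and satisfy $Ric\geq0$.

A harmonic map $u=(u^1,\dots,u^k):B(p,r)\to\R^k$ is an \emph{$\epsilon$-splitting map} if, for all $a$ and $b$,
\[
|\nabla u^a|\leq1+\epsilon,\qquad\fint_{B(p,r)}\bigl|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}\bigr|^2\leq\epsilon^2,\qquad r^2\fint_{B(p,r)}|\nabla^2u^a|^2\leq\epsilon^2.
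\]
Integrating the Bochner formula against a Cheeger--Colding cut-off function gives
\begin{equation}\label{eq:Bochner}
r^2\fint_{B(p,r/2)}Ric(\nabla u^a,\nabla u^a)\leq C\epsilon,
\end{equation}
where $C$ is a universal constant.

\begin{thm}[Cheeger and Colding, \cite{CC96}, \cite{CC97}; see also \cite{CN15}, Section 1]\label{thm:splitting}
Let $(M_j,p_j)$ converge to $(X,p)$, possibly with collapsing.
\begin{enumerate}
\item If $X$ contains a line, then it splits isometrically as $\R\times X'$. Any renormalized limit measure splits accordingly, with the Lebesgue measure on $\R$.
\item If $X=\R^k\times X'$, then each ball $B(p_j,r)$ carries $\epsilon_j$-splitting maps to $\R^k$, with $\epsilon_j\to0$, which converge to the projection.
\item Conversely, if maps $u_j$ with $u_j(p_j)=0$ are splitting maps to $\R^k$ on each ball $B(p_j,r)$, with errors tending to zero, then $X=\R^k\times X'$ and a subsequence of $(u_j)$ converges to the projection.
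\end{enumerate}
\end{thm}

\begin{thm}[Colding, \cite{Col97}; Cheeger and Colding, \cite{CC96}, \cite{CC97}]\label{thm:CC}
Let $(M_j,p_j)$ converge to $(X,p)$ without collapsing. Then the volumes of balls converge to the Hausdorff measures of the limit balls.

If $\Theta(x,\cdot)$ is constant on $(0,\infty)$, then $X$ is a metric cone with vertex $x$. If $\Theta(x,r)=1$, then $B(x,r)$ is Euclidean. Every tangent cone of $X$ is a metric cone, and $X$ is not a half-space.
\end{thm}

\begin{thm}[Slicing theorem, Cheeger and Naber, \cite{CN15}]\label{thm:slicing}
For every $\epsilon>0$ there exists $\epsilon'>0$ with the following property. Let $u:B(p,2)\to\R^2$ be an $\epsilon'$-splitting map with $u(p)=0$. Then there is a subset $G$ of the unit disc, whose complement has area less than $\epsilon$, such that the following holds for all $b\in G$. The level set $u^{-1}(b)$ is nonempty, and for all $x\in u^{-1}(b)\cap B(p,1)$ and $r\leq1$, there is $A\in GL_2(\R)$ such that $A\circ u$ is an $\epsilon$-splitting map on $B(x,r)$.
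\end{thm}

We emphasize that this theorem only requires a lower bound on the Ricci curvature.

\subsection{An elliptic estimate with a parameter}

\begin{lem}\label{lem:elliptic}
Let $s\geq3$ be an integer and $c>0$. Let $g$ be a metric of class $H^{s+2}$ on a ball $B\subset\R^4$, and let $B'\Subset B$. Suppose that a tensor $v\in H^{s-2}(B)$ satisfies
\[
(c+\tau\Delta^3)v=f_0+\tau f_1,
\]
with $\tau>0$, $f_0\in H^{s-1}(B)$ and $f_1\in H^{s-7}(B)$. Then $v\in H^{s-1}(B')$, and
\[
\|v\|_{H^{s-1}(B')}\leq C\bigl(\|f_0\|_{H^{s-1}(B)}+\|f_1\|_{H^{s-7}(B)}+\|v\|_{H^{s-2}(B)}\bigr).
\]
The constant $C$ depends on $s$, $c$, the two balls and the $H^{s+2}$ norms of $g$ and $g^{-1}$, but not on $\tau$.
\end{lem}
\begin{proof}
For fixed $\tau$, the fact that $v\in H^{s-1}_{loc}$ is interior elliptic regularity. It remains to prove the uniform estimate.

For the Euclidean metric and a compactly supported $v$, we use the Fourier transform. The frequencies $|\xi|\leq1$ are controlled by $\|v\|_{H^{s-2}}$. For $|\xi|\geq1$, the two multipliers
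\[
\frac1{c+\tau|\xi|^6}\qquad\text{and}\qquad\frac{\tau|\xi|^6}{c+\tau|\xi|^6}
\]
are bounded independently of $\tau$.

In general, we multiply $v$ by a cut-off function $\phi$ supported in a small ball, and we freeze the leading coefficients at its center. All the resulting error terms carry the factor $\tau$, so they can be included in $f_1$. Since $H^{s+2}\subset C^2$, the multiplication theorem and interpolation bound their $H^{s-7}$ norm by
\[
\kappa\|\phi v\|_{H^{s-1}}+C\|v\|_{H^{s-2}(B)},
\]
where $\kappa$ tends to zero with the radius of the ball. We fix this radius so that the first term can be absorbed, and cover $B'$ by finitely many such balls.
\end{proof}

\end{document}
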